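\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\ee}{\mathbf e}
\newcommand{\NN}{\mathcal N}
\newcommand{\ZZ}{\mathcal Z}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Haar gates, entanglement and the KPZ equation]
{Haar distributed gates, entanglement growth and the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a chain of sites of dimension $q$ evolve under a brickwork circuit of independent Haar unitary gates. We prove that, as $q\to\infty$, its second R\'enyi entanglement entropy, centered and observed on times of order $q^8$ and distances of order $q^4$, converges in distribution to the solution of the Kardar--Parisi--Zhang equation, as predicted by Zhou and Nahum.
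\end{abstract}
\maketitle

\section{Introduction}
Let $\omega_t(x)$ be independent symmetric signs. Set $z_0=1$ and
\[
z_t(x)=\tfrac12\big(z_{t-1}(x-1)+z_{t-1}(x+1)\big)\big(1+\varepsilon\omega_t(x)\big).
\]
This is the partition function of a directed polymer. Alberts, Khanin and Quastel \cite{AKQ} showed that, on times of order $\varepsilon^{-4}$ and distances of order $\varepsilon^{-2}$, $\log z$ is governed by the Kardar--Parisi--Zhang (KPZ) equation. We obtain a limit theorem of this kind in which Haar unitary matrices take the place of the signs, and the purity of a quantum state takes the place of $z$.

Attach a copy of $\mathbb C^q$ to each \emph{site} $s\in\mathbb Z+\frac12$ with $|s|<\ell$. An integer $x$ is called a \emph{cut}, and $B_x=\{x-\frac12,x+\frac12\}$ is the pair of sites next to it. Let
\[
\mathbb L=\{(t,x)\in\mathbb Z^2:\ t\ge0,\ x+t\text{ even}\}.
\]
For $(t,x)\in\mathbb L$ with $t\geq1$ and $|x|<\ell$, the \emph{gate} $U_{t,x}$ is a Haar distributed element of $\mathbb U(q^2)$ acting on $B_x$. All the gates are independent. Starting from a deterministic unit vector $\psi_0$, put $\psi_t=\big(\prod_xU_{t,x}\big)\psi_{t-1}$. Let $\rho_t^x$ be the partial trace of $\psi_t\psi_t^*$ over the sites to the right of $x$. The number $\Tr(\rho_t^x)^2$ is the \emph{purity}, and
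\[
S_t(x)=-\log\Tr(\rho_t^x)^2
\]
is the second R\'enyi entanglement entropy. We define a two-parameter process $H^{(q)}$ by
\[
H^{(q)}\Big(\frac t{q^8},\frac x{q^4}\Big)=S_t(x)-t\log\frac{q^2+1}{2q},\qquad(t,x)\in\mathbb L,
\]
with affine interpolation on the triangles of $\mathbb L$ with vertices $(t,x-1)$, $(t,x+1)$, $(t\pm1,x)$.

\begin{thm}\label{main}
Let $q\to\infty$ with $\ell/q^8\to\infty$. Assume that $H^{(q)}(0,\cdot)$ converges locally uniformly to a continuous function $H_0$. Then, for the topology of uniform convergence on compact subsets of $[0,\infty)\times\mathbb R$, $H^{(q)}$ converges in distribution to $H=-\log\ZZ$, where
\begin{equation}\label{she}
\partial_T\ZZ=\tfrac12\partial_X^2\ZZ+\tfrac12\ZZ\dot W,\qquad\ZZ(0,\cdot)=\exp(-H_0),
\end{equation}
and $\dot W$ is a space-time white noise. In other words, $H$ is the Hopf--Cole solution of the KPZ equation
\[
\partial_TH=\tfrac12\partial_X^2H-\tfrac12(\partial_XH)^2-\tfrac12\dot W .
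\]
\end{thm}

The basic example is a product state, for which $H_0=0$. The exponent $1/3$ then appears on longer times.

\begin{cor}\label{tw}
Let $\psi_0$ be a product state and $t=2\lfloor q^8T/2\rfloor$. As $q\to\infty$ and then $T\to\infty$,
\[
\Big(\frac{128\,q^8}{t}\Big)^{1/3}\Big(t\log\frac{q^2+1}{2q}+\frac t{384\,q^8}-S_t(0)\Big)
\]
converges in distribution to the GOE Tracy--Widom law.
\end{cor}

The problem comes from Nahum, Ruhman, Vijay and Haah \cite{NRVH}, who conjectured that the growth of entanglement under noisy unitary dynamics belongs to the KPZ class; see \cite{FKNV} for a survey. They supported the conjecture by simulations and by a solvable case, the logarithm of the Schmidt rank when the gates are placed at random positions. In that case the fluctuations come from the positions alone. For the brickwork circuit, the mean purity was computed in \cite{NVH,KRPS}. Zhou and Nahum \cite{ZN} then studied $S_t(x)$ by the replica method and an expansion in $1/q$. They found an attraction of order $q^{-4}$ between replicas, and predicted KPZ fluctuations on the time scale $q^8$ together with the correction $1/(384q^8)$ to the growth rate. Their derivation is not rigorous, and it is the closest earlier work.

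The rigorous results that we know beyond the mean purity concern mixing: convergence to designs and spectral gaps \cite{BHH,BH}, and bounds on rare fluctuations of entropies at late times \cite{CHR}. They give neither the size nor the law of the fluctuations while the entropy grows. To our knowledge, Theorem \ref{main} is the first proof of KPZ fluctuations produced by Haar gates. It establishes the prediction of \cite{ZN} at the scale where the KPZ equation is expected. The conjecture of \cite{NRVH} at fixed $q$ remains open.

Our method is that of Donati-Martin and Rouault \cite{DR}. They studied the sum of the squared moduli of the entries in a truncation of a Haar matrix $U$, and proved a two-parameter limit theorem from the cumulants of the variables $\Tr(FUEU^*)$. The effect of one gate on the purity is a sum of the same type, for the matrix of $E\mapsto UEU^*$, and their bound on the fourth cumulant controls it. A new difficulty is that this sum has weights, which depend on the whole past of the circuit. For an arbitrary state the relative fluctuation caused by a gate can be of order $q^{-1}$, which is too large. We show that after $O(\log q)$ layers it is of order $q^{-2}$, and we compute its variance.

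Section 2 collects notation and quoted results. Section 3 treats a single gate. In Section 4 we apply these estimates along the circuit and prove Theorem \ref{main} in two steps: tightness, then identification of the limit by the martingale method of Bertini and Giacomin \cite{BG}. Section 5 contains the proof of Corollary \ref{tw} and further remarks.

\section{Preliminaries}
The Hilbert--Schmidt norm is denoted by $\|\cdot\|$, and the $L^p$ norm of a random variable by $\|\cdot\|_p$, where $p\ge2$ is fixed. Constants $C$ may depend on $p$ but not on $q$, and $q$ is assumed large enough in terms of $p$. We write $n=q^2$.

\subsection{Permutations}
For a permutation $\alpha$ of $\{1,2,3,4\}$, let $\#\alpha$ be its number of cycles. Let $\Tr_\alpha(E_1,\dots,E_4)$ be the product, over the cycles of $\alpha$, of the traces of the corresponding ordered products. The set $\mathcal D$ of the nine permutations without fixed point is the union of
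\[
\mathcal D_0=\{(12)(34)\},\qquad\mathcal D_2=\{(13)(24),(14)(23),(1324),(1423)\},
\]
and the set $\mathcal D_1$ of the four $4$-cycles in which $1$ and $2$ are neighbors.

\subsection{Cumulants}
Let $\kappa_4$ be the classical fourth cumulant. For centered random variables,
\begin{multline}\label{wick}
\E X_1X_2X_3X_4-\E X_1X_2\,\E X_3X_4\\
=\E X_1X_3\,\E X_2X_4+\E X_1X_4\,\E X_2X_3+\kappa_4(X_1,\dots,X_4).
\end{multline}

\begin{prop}\label{cum}
Let $U$ be Haar distributed in $\mathbb U(n)$, $n\geq4$, and let $X_i=\Tr(F_iUE_iU^*)$, where the $E_i$ and $F_i$ are deterministic and traceless. Then $\E X_i=0$,
\[
\E X_1X_2=\frac{\Tr(E_1E_2)\Tr(F_1F_2)}{n^2-1},
\]
and
\[
\kappa_4(X_1,\dots,X_4)=\sum_{\alpha,\beta\in\mathcal D}c_{\alpha\beta}\Tr_\alpha(E_1,\dots,E_4)\Tr_\beta(F_1,\dots,F_4),
\]
where the $c_{\alpha\beta}$ depend only on $n,\alpha,\beta$ and satisfy $|c_{\alpha\beta}|\le Cn^{-2-\#\alpha-\#\beta}$.
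\end{prop}

This is contained in \cite[Sections 3.2 and 3.3.2]{DR}, which rely on \cite{Co,MSS}. There the coefficient of $\Tr_\alpha\Tr_{\beta^{-1}}$ is a sum, over partitions $A$, of relative Weingarten cumulants of order $n^{-8-\#(\beta\alpha^{-1})+2\#A}$, and these partitions satisfy $2\#A+\#\alpha+\#\beta-\#(\beta\alpha^{-1})\le6$. Permutations with a fixed point do not contribute here because the matrices are traceless.

\subsection{Matrices as tensors}
An operator on a set of sites is a vector in a tensor product of copies of the Hilbert space $M_q(\mathbb C)$. Each site carries two \emph{legs}, its row index and its column index. Let $\ee=q^{-1/2}I$, a unit vector. For a site $s$, let $\Pi_s$ be the orthogonal projection onto the vectors whose factor at $s$ is $\ee$, and let $K_s=\sqrt q\,\Tr_s$, where $\Tr_s$ is the partial trace. Thus
\begin{equation}\label{KPi}
\Pi_sv=q^{-1}(K_sv)\otimes\ee .
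\end{equation}
For a pair $B=\{a,b\}$ put $\Pi_B=\Pi_a\Pi_b$. We write $Q_s=1-\Pi_s$ and $Q_B=1-\Pi_B$, and call $v$ \emph{traceless on $B$} if $\Pi_Bv=0$. If a unitary $U$ acts on $B$, the map $O_Uv=UvU^*$ is an isometry which commutes with $\Pi_B$. All these maps send self-adjoint operators to self-adjoint operators.

Given a set $\Lambda$ of legs, arrange the entries of $v$ in a matrix $v_\Lambda$ whose rows are indexed by the legs in $\Lambda$ and whose columns are indexed by the others. Put
\[
\sigma_\Lambda(v)=v_\Lambda v_\Lambda^*,\qquad P_\Lambda(v)=\|\sigma_\Lambda(v)\| .
\]
In such subscripts a site stands for its two legs. Since $P_\Lambda^{1/2}$ is a Schatten $4$-norm,
\begin{equation}\label{tri}
P_\Lambda(v)\le P_\emptyset(v)=\|v\|^2,\qquad P_\Lambda(v+v')\le2P_\Lambda(v)+2P_\Lambda(v').
\end{equation}
Moreover $P_\Lambda$ is multiplicative under tensor products, and is unchanged by isometries acting on legs outside $\Lambda$.

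Let $R$ and $R'$ be the sets of row legs and of column legs of a pair $B$. If $\Lambda$ contains no leg of $B$, we define
\[
\NN_\Lambda(v)=q^{-2}P_\Lambda(v)+q^{-1}\big(P_{\Lambda\cup R}(v)+P_{\Lambda\cup R'}(v)+P_{\Lambda\cup B}(v)\big).
\]
The pair $B$ will always be the one on which the gate under consideration acts. Note that $\NN_\Lambda(v)\le4q^{-1}\|v\|^2$.

\subsection{The stochastic heat equation}
For a bounded, continuous and positive initial condition, the mild solution of \eqref{she} is continuous and almost surely positive everywhere \cite{Mu}. Its law is characterized as follows \cite[Proposition 4.11]{BG}.

\begin{prop}\label{mp}
Let $\ZZ$ be a continuous random field with $\ZZ_0=\exp(-H_0)$ bounded, such that $\sup_{T\le T_0,\,X\in\mathbb R}\E\ZZ_T(X)^2<\infty$ for every $T_0$. Suppose that, for every $\varphi\in C_c^\infty(\mathbb R)$, the processes
\[
M_T=\langle\ZZ_T,\varphi\rangle-\langle\ZZ_0,\varphi\rangle-\frac12\int_0^T\langle\ZZ_S,\varphi''\rangle\,dS
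\quad\text{and}\quad
M_T^2-\frac14\int_0^T\langle\ZZ_S^2,\varphi^2\rangle\,dS
\]
are martingales. Then $\ZZ$ has the law of the mild solution of \eqref{she}.
\end{prop}

\section{A single gate}
In this section $U$ is Haar distributed in $\mathbb U(n)$ and acts on $B=\{a,b\}$, where the two sites play symmetric roles. The tensor $v$ is deterministic and traceless on $B$. It may have any number of other legs.

\subsection{A preliminary remark on moments}
\begin{lem}\label{hyp}
Let $\Phi$ be a function on $\mathbb U(n)$ with values in a finite-dimensional Hilbert space, whose coordinates are linear combinations of entries of $(U\otimes\bar U)^{\otimes2}$ and of constants. Then $(\E\|\Phi\|^p)^{1/p}\le C(\E\|\Phi\|^2)^{1/2}$.
\end{lem}

\begin{proof}
By Minkowski's inequality we may assume that $\Phi$ is scalar. It does not depend on the phase of $U$, so we may work on $SU(n)$. For the Hilbert--Schmidt metric this group has Ricci curvature $n/2$ \cite[Appendix F]{AGZ}. The theorems of Bakry--\'Emery and Gross \cite[Chapter 5]{BGL} give $\|e^{\tau\Delta}\Psi\|_p\le\|\Psi\|_2$ for all $\Psi$, when $e^{n\tau}=p-1$. The Casimir operator is at most $n$ in the representations $U$ and $\bar U$, hence at most $16n$ in a tensor product of four of them. So the space of functions considered is invariant under $\Delta$, and $0\le-\Delta\le16n$ on it. Taking $\Psi=e^{-\tau\Delta}\Phi$ gives $\|\Phi\|_p\le(p-1)^{16}\|\Phi\|_2$.
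\end{proof}

\subsection{Combinatorics of the fourth cumulant}
Let $\Lambda$ be a set of legs outside $B$, and write
\[
v=\sum_{i,k}E_{ik}\otimes|i,k\rangle .
\]
Here the $E_{ik}$ are traceless $n\times n$ matrices, $i$ runs over the values of the legs in $\Lambda$, and $k$ over those of the remaining legs outside $B$. Let $f=\sum_{j,l}F_{jl}\otimes|j,l\rangle$ be a second deterministic tensor, traceless on $B$. Its legs outside $B$ are new ones, and $j$ corresponds to a subset $\Lambda'$ of them. Consider
\[
Y=\sum_{i,j,k,l}\Tr(F_{jl}^*UE_{ik}U^*)\,|i,j,k,l\rangle,\qquad\sigma=\sigma_{\Lambda\cup\Lambda'}(Y).
\]
The next statement resembles the decoupling inequalities of quantum information theory \cite{DBWR}, with $O_U$ in the role of the random unitary.

\begin{prop}\label{dec}
We have
\[
\|\E\sigma\|=\frac{P_\Lambda(v)P_{\Lambda'}(f)}{n^2-1},\qquad
\big(\E\|\sigma-\E\sigma\|^p\big)^{1/p}\le\frac Cn\,\NN_\Lambda(v)\,\NN_{\Lambda'}(f).
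\]
\end{prop}

\begin{proof}
The entries of $\sigma$ are
\[
\sigma_{ij,i'j'}=\sum_{k,l}\Tr(F_{jl}^*UE_{ik}U^*)\Tr(F_{j'l}UE_{i'k}^*U^*).
\]
By Proposition \ref{cum}, $(n^2-1)\E\sigma=\sigma_\Lambda(v)\otimes\overline{\sigma_{\Lambda'}(f)}$, which proves the first formula. For the second one it is enough to take $p=2$, by Lemma \ref{hyp}. Set
\[
\mathcal E_\alpha=\sum_{i,i',k,k'}\Tr_\alpha(E_{ik},E_{i'k}^*,E_{ik'}^*,E_{i'k'}),
\]
and define $\mathcal F_\beta$ in the same way from the matrices $F_{jl}^*$. By \eqref{wick} and Proposition \ref{cum},
\begin{equation}\label{expand}
\E\|\sigma-\E\sigma\|^2=\sum_{\alpha=(13)(24),\,(14)(23)}\frac{\mathcal E_\alpha\mathcal F_\alpha}{(n^2-1)^2}+\sum_{\alpha,\beta\in\mathcal D}c_{\alpha\beta}\mathcal E_\alpha\mathcal F_\beta .
\end{equation}
We bound $\mathcal E_\alpha$ in each of the three classes.
\begin{itemize}
\item If $\alpha\in\mathcal D_0$, then $\mathcal E_\alpha=P_\Lambda(v)^2$.
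\item If $\alpha\in\mathcal D_1$, the first two matrices are multiplied together, and so are the last two. The entries of the matrices $\sum_kE_{ik}E_{i'k}^*$ are those of $\sigma_{\Lambda\cup R}(v)$, and the entries of the matrices $\sum_kE_{i'k}^*E_{ik}$ are those of $\sigma_{\Lambda\cup R'}(v)$. The Cauchy--Schwarz inequality gives $|\mathcal E_\alpha|\le P_{\Lambda\cup R}(v)^2+P_{\Lambda\cup R'}(v)^2$.
\item If $\alpha\in\mathcal D_2$, every matrix index of $\sum_kE_{ik}\otimes E_{i'k}^*$ is contracted with an index of its adjoint. The entries of these tensors are those of $\sigma_{\Lambda\cup B}(v)$, so $|\mathcal E_\alpha|\le P_{\Lambda\cup B}(v)^2$.
\end{itemize}
Consequently
\begin{equation}\label{Ebound}
\sum_{\alpha\in\mathcal D}n^{-\#\alpha}|\mathcal E_\alpha|\le C\NN_\Lambda(v)^2 .
\end{equation}
The same bound holds for $f$, since taking adjoints only exchanges $R$ and $R'$. Every coefficient in \eqref{expand} is $O(n^{-2-\#\alpha-\#\beta})$, and the result follows.
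\end{proof}

\begin{cor}\label{three}
Let $\Lambda$ be a set of legs outside $B$, and let $\Lambda'$ consist of one or both legs of $a$. Then
\begin{align}
\big\|P_{\Lambda\cup\Lambda'}(O_Uv)\big\|_p&\le Cq^{-1/2}\|v\|^2,\label{c1}\\
\big\|P_{\Lambda\cup a}(O_Uv)-q^{-1}P_\Lambda(v)\big\|_p&\le C\NN_\Lambda(v),\label{c2}\\
\big\|P_{\Lambda\cup a}(K_bO_Uv)\big\|_p&\le Cq\,\NN_\Lambda(v).\label{c3}
\end{align}
\end{cor}

\begin{proof}
For a leg $\nu$, let $\Omega_\nu=\sum_{i=1}^q|i,i\rangle$ join $\nu$ to a new copy of it. The value of $P$ on $\Omega_\nu$ is $\sqrt q$ if exactly one of its two legs is retained, and $q$ otherwise. The value of $P$ on $\ee$ is $q^{-1/2}$ if exactly one leg is retained, and $1$ otherwise.

Let $\Omega$ be the tensor product of the $\Omega_\nu$ over the four legs of $B$, and take $f=Q_B\Omega$. Then $Y=O_Uv$, with the new legs playing the role of the legs of $B$, and $\|f-\Omega\|=1$. If the set of retained legs of $B$ and the set of retained copies differ in $d$ places, \eqref{tri} gives $P(f)\le2q^{4-d/2}+2$. When $\Lambda'$ is compared with $\emptyset$, $R$, $R'$ or $R\cup R'$, we always have $d\ge1$. Hence $P_{\Lambda'}(f)\le Cq^{7/2}$ and $\NN_{\Lambda'}(f)\le Cq^{5/2}$, and Proposition \ref{dec} gives \eqref{c1}.

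If $\Lambda'=a$, then $d=2$ in all four cases, so $\NN_{\Lambda'}(f)\le Cq^2$. Moreover $\sigma_{\Lambda'}(f)=q^2\,\mathrm{Id}-|\ee\rangle\langle\ee|$ has norm $q^3+O(1)$. This gives \eqref{c2}.

Finally let $\Omega$ be the product of the $\Omega_\nu$ over the two legs of $a$, and take $f=qQ_B(\Omega\otimes\ee)$. Then $Y=K_bO_Uv$. Retain both copies, together with $\emptyset$, $R$, $R'$ or $R\cup R'$. The value of $P$ on $q\,\Omega\otimes\ee$ is then $q^3$, $q^3$, $q^3$ or $q^4$ respectively, and $\|f-q\,\Omega\otimes\ee\|^2=q^2$. Hence $P_{\Lambda'}(f)$ and $\NN_{\Lambda'}(f)$ are $O(q^3)$, which gives \eqref{c3}.
\end{proof}

\subsection{Computation of the variance}
\begin{prop}\label{var}
Let $v$ be self-adjoint, and let
\[
\zeta=\|K_bO_Uv\|^2-\frac{q^2}{q^2+1}\|v\|^2 .
\]
Then $\E\zeta=0$, $\|\zeta\|_p\le C\|\zeta\|_2$, and
\begin{equation}\label{varf}
\big|\E\zeta^2-2q^{-2}P_B(v)^2\big|\le Cq^{-2}\NN_\emptyset(v)^2 .
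\end{equation}
In particular
\begin{equation}\label{norm}
\big\|\,\|K_bO_Uv\|^2\big\|_p\le(1+C/q)\|v\|^2 .
\end{equation}
\end{prop}

\begin{proof}
Choose an orthonormal basis of $M_q(\mathbb C)$ which consists of self-adjoint matrices and contains $\ee$. Let $(F_j)$ be the corresponding product basis on $B$, with $\ee\otimes\ee$ removed. Let $J_a$ be the set of the $q^2-1$ indices for which the factor of $F_j$ at $b$ is $\ee$, and define $J_b$ symmetrically. Expand $v$ in the product basis of the other sites. Its coefficients $E_k$ are self-adjoint and traceless. With $X_{jk}=\Tr(F_jUE_kU^*)$,
\[
\|K_bO_Uv\|^2=q^2\sum_{j\in J_a}\sum_kX_{jk}^2,\qquad\|v\|^2=\sum_{j,k}X_{jk}^2 .
\]
The first sum is the analogue of the truncated sum of \cite{DR}. We get
\[
\zeta=\sum_{j,k}\phi_jX_{jk}^2,\qquad\phi_j=q^2\Big(\mathbf 1_{j\in J_a}-\frac1{q^2+1}\Big),
\]
with
\[
\sum_j\phi_j=0,\qquad\sum_j\phi_j^2=q^6\,\frac{q^2-1}{q^2+1}.
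\]
Hence $\E\zeta=0$. Moreover $\E\zeta^2$ is given by the right side of \eqref{expand}, with $\Lambda=\emptyset$ and
\[
\mathcal F_\beta=\sum_{j,l}\phi_j\phi_l\Tr_\beta(F_j,F_j,F_l,F_l).
\]
For $\alpha=(13)(24)$ or $(14)(23)$ we have $\mathcal E_\alpha=P_B(v)^2$ and $\mathcal F_\alpha=\sum_j\phi_j^2$. So the first sum in \eqref{expand} equals $2q^{-2}(1+O(q^{-2}))P_B(v)^2$.

For every matrix $M$ on $B$, completeness of the bases gives
\[
\sum_jF_jMF_j=\Tr(M)I-q^{-2}M,\qquad\sum_{j\in J_a}F_jMF_j=\Pi_aM-q^{-2}M .
\]
Taking $M=I$ shows that $\sum_j\phi_jF_j^2$ is scalar. Its trace is $\sum_j\phi_j=0$, so it vanishes. Therefore $\mathcal F_\beta=0$ for $\beta\in\mathcal D_0\cup\mathcal D_1$. Taking $M=F_l$ gives
\[
\sum_j\phi_jF_jF_lF_j=q^2\Big(\mathbf 1_{l\in J_b}-\frac1{q^2+1}\Big)F_l .
\]
For the two $4$-cycles of $\mathcal D_2$ we deduce $\mathcal F_\beta=q^2\sum_{l\in J_b}\phi_l$, whose modulus is at most $q^4$. Altogether $\sum_\beta n^{-\#\beta}|\mathcal F_\beta|\le Cq^2$. By \eqref{Ebound}, the second sum in \eqref{expand} is $O(q^{-2}\NN_\emptyset(v)^2)$. Since $P_B(v)\le q\NN_\emptyset(v)$, this proves \eqref{varf}.

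It follows that $\|\zeta\|_2\le Cq^{-1}\|v\|^2$. Lemma \ref{hyp} gives the remaining assertions.
\end{proof}

\section{The circuit}
We only consider points $(t,x)$ in the triangle $|x|+t\le2\lfloor\ell/4\rfloor$, so that the ends of the chain play no role. After rescaling, this triangle eventually contains any compact subset of $[0,\infty)\times\mathbb R$. Let $\mathcal G_t$ be the $\sigma$-field generated by the first $t$ layers of gates.

\subsection{Two recursions}
Put
\[
\lambda=\frac{2q}{q^2+1},\qquad c=\frac1{q\lambda}=\frac{1+q^{-2}}2,\qquad r_t^x=\lambda^{-t/2}\rho_t^x,\qquad z_t(x)=\|r_t^x\|^2 .
\]
Then $H^{(q)}=-\log z$ at the rescaled points of $\mathbb L$, and $z_0\le1$. For $x+t$ odd, let
\[
u_{t,x}=Q_{B_x}r_t^{x+1},\qquad\gamma_{t,x}=\|u_{t,x}\|^2 .
\]
This is the part of the state that the next gate $U_{t+1,x}$ can modify. Sorting operators by the position of their last nontrivial site is an idea taken from \cite{NVH,KRPS}.

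We name the sites near $x$ by
\[
a'=x-\tfrac32,\qquad a=x-\tfrac12,\qquad b=x+\tfrac12,\qquad b'=x+\tfrac32 .
\]
We write $O_{t,y}$ for the conjugation by $U_{t,y}$. The symbol $O_t$ denotes the product of those $O_{t,y}$ for which $B_y$ is among the sites of the vector acted upon.

\begin{lem}\label{rec}
Let $x+t$ be odd. Then $\gamma_{t,x}=z_t(x+1)-q^{-2}z_t(x-1)$ and
\begin{equation}\label{dshe}
z_{t+1}(x)=\tfrac12\big(z_t(x-1)+z_t(x+1)\big)+\xi_{t+1}(x),
\end{equation}
where $\xi_{t+1}(x)=c\zeta$ and $\zeta$ is the variable of Proposition \ref{var} for $v=u_{t,x}$ and $U=U_{t+1,x}$. If $t\ge1$, we also have the orthogonal decomposition
\begin{equation}\label{urec}
u_{t,x}=\sqrt c\,\big(Q_aw^-+w^+\big),
\end{equation}
where
\[
w^-=(O_tu_{t-1,x-1})\otimes\ee,\qquad w^+=K_{b'}O_tu_{t-1,x+1}.
\]
\end{lem}

\begin{proof}
By \eqref{KPi},
\[
r_t^{x+1}=u_{t,x}+q^{-1}r_t^{x-1}\otimes\ee\otimes\ee ,
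\]
which gives the formula for $\gamma_{t,x}$. Next, $r_{t+1}^x=\sqrt c\,K_bO_{t+1}r_t^{x+1}$. The image of the first term above is annihilated by $\Pi_a$, and the image of the second is fixed by $\Pi_a$. Hence
\[
z_{t+1}(x)=c\,\|K_bO_{t+1,x}u_{t,x}\|^2+c\,z_t(x-1).
\]
Since $cq^2/(q^2+1)=1/2$, this is \eqref{dshe}.

For \eqref{urec}, write $Q_{B_x}=Q_a\Pi_b+Q_b$. No gate of layer $t$ crosses the cut $x$, so
\[
\Pi_br_t^{x+1}=q^{-1/2}r_t^x\otimes\ee=\sqrt c\,(O_tr_{t-1}^x)\otimes\ee .
\]
As $Q_a=Q_aQ_{B_{x-1}}$, the first term of \eqref{urec} follows. For the second, use $r_t^{x+1}=\sqrt c\,K_{b'}O_tr_{t-1}^{x+2}$ and $Q_bK_{b'}=K_{b'}Q_{B_{x+1}}$. The two terms are orthogonal because $\Pi_b$ fixes the first and annihilates the second.
\end{proof}

Given $\mathcal G_t$, the variables $\xi_{t+1}(x)$ are centered, and independent for distinct $x$. We denote their conditional variances by $V_{t+1}(x)$.

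\subsection{The variance of the noise}
For a family $Y_{t,x}$, let $[Y]_t$ be the maximum of $\|Y_{t,x}\|_p$ over the points of the triangle at time $t$ with the appropriate parity. Put
\[
m_t=\max\big(1,[z]_0,\dots,[z]_t\big),\qquad\theta=3/4 .
\]
Then $[\gamma]_t\le m_t$. We need three more quantities, for $x+t$ odd:
\[
h^{(j)}_{t,x}=\|\Pi_{B_{x-2j}}u_{t,x}\|^2,\qquad
\pi_{t,x}=\max_\Lambda P_\Lambda(u_{t,x}),\qquad
g_{t,x}=P_{B_x}(u_{t,x}).
\]
Here $j\in\{0,1,2\}$, and $h^{(0)}=0$. The maximum is over the nonempty unions $\Lambda$ of the following four sets: the row legs of $B_{x-2}$, its column legs, the row legs of $B_x$, and its column legs. Each of the three quantities is at most $\gamma_{t,x}$. We estimate them in this order, using each bound to get the next.

\begin{lem}\label{crude}
For $t\ge0$,
\[
[h^{(1)}]_t+[h^{(2)}]_t\le C(q^{-2}+\theta^t)m_t,\qquad[\pi]_t\le C(q^{-1/2}+\theta^t)m_t .
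\]
\end{lem}

\begin{proof}
The case $t=0$ is clear. Let $t\ge1$, $j\in\{1,2\}$ and $y=x-2j+1$. The map $O_{t,y}$ commutes with the other gates of its layer and with $K_{b'}$. Hence
\begin{equation}\label{indep}
w^\pm=O_{t,y}\tilde w^\pm,\quad\text{where $\tilde w^\pm$ is independent of $U_{t,y}$.}
\end{equation}
The projection $\Pi_{B_y}$ commutes with $O_t$ and $K_{b'}$. Applying \eqref{norm} conditionally to the gate $U_{t,x+1}$, we get $\big\|\,\|w^\pm\|^2\big\|_p\le2m_t$ and
\begin{equation}\label{holes}
\begin{aligned}
\big\|\,\|\Pi_{B_y}w^-\|^2\big\|_p&\le[h^{(j-1)}]_{t-1},\\
\big\|\,\|\Pi_{B_y}w^+\|^2\big\|_p&\le(1+C/q)[h^{(j)}]_{t-1}.
\end{aligned}
\end{equation}
For either site $s$ of $B_y$, \eqref{KPi} and \eqref{norm}, applied to $U_{t,y}$ and $Q_{B_y}\tilde w^\pm$, give
\begin{equation}\label{small}
\big\|\,\|\Pi_sQ_{B_y}w^\pm\|^2\big\|_p\le Cq^{-2}m_t .
\end{equation}
Since $\Pi_{B_{x-1}}w^-=0$, a special case is
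\begin{equation}\label{Pia}
\big\|\,\|\Pi_aw^-\|^2\big\|_p\le Cq^{-2}m_t .
\end{equation}

Take $s=y-\frac12$, which belongs to both $B_y$ and $B_{x-2j}$. By \eqref{urec},
\[
h^{(j)}_{t,x}\le\|\Pi_su_{t,x}\|^2\le c\sum_\pm\Big(\|\Pi_{B_y}w^\pm\|^2+\|\Pi_sQ_{B_y}w^\pm\|^2\Big).
\]
For large $q$ we have $c(1+C/q)\le2/3$, so \eqref{holes} and \eqref{small} yield
\[
[h^{(j)}]_t\le\tfrac23\big([h^{(j-1)}]_{t-1}+[h^{(j)}]_{t-1}\big)+Cq^{-2}m_t .
\]
Solving for $j=1$ and then for $j=2$ gives $[h^{(j)}]_t\le(t+1)(2/3)^t+Cq^{-2}m_t$. This proves the first bound.

Now let $\Lambda$ be one of the sets in the definition of $\pi_{t,x}$. Take $y=x-3$ if $\Lambda$ meets $B_{x-2}$, and $y=x-1$ otherwise. Then $\Lambda$ contains a leg of the right site of $B_y$ and no leg of its left site. By \eqref{tri},
\[
P_\Lambda(w^\pm)\le2\|\Pi_{B_y}w^\pm\|^2+2P_\Lambda\big(O_{t,y}Q_{B_y}\tilde w^\pm\big).
\]
We bound the first term by \eqref{holes} and the first part of the lemma, and the second by \eqref{indep} and \eqref{c1}. This gives $\|P_\Lambda(w^\pm)\|_p\le C(q^{-1/2}+\theta^t)m_t$. We conclude by \eqref{urec}, \eqref{Pia} and \eqref{tri}.
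\end{proof}

\begin{lem}\label{sharp}
For $t\ge1$ and $x+t$ odd,
\[
\Big\|g_{t,x}-\frac{z_{t-1}(x)}{2q}\Big\|_p\le C\big(q^{-5/4}+\theta^{t/2}\big)m_t .
\]
\end{lem}

\begin{proof}
Write $P=P_{B_x}$ and $\delta=(q^{-3/2}+\theta^t)m_t$. The gates $U_{t,y}$ with $y\le x-3$ act outside $B_x$, so they do not affect $P$.

\emph{The term $w^-$.} We have $P(w^-)=P_a(O_{t,x-1}u_{t-1,x-1})$. Apply \eqref{c2} with $B=B_{x-1}$ and $\Lambda=\emptyset$. Since
\[
\NN_\emptyset(u_{t-1,x-1})\le q^{-2}\gamma_{t-1,x-1}+3q^{-1}\pi_{t-1,x-1},
\]
Lemma \ref{crude} gives
\begin{equation}\label{wminus}
\big\|P(w^-)-q^{-1}\gamma_{t-1,x-1}\big\|_p\le C\delta .
\end{equation}

\emph{The term $w^+$.} We have $P(w^+)=P(O_{t,x-1}w)$, where
\[
w=K_{b'}O_{t,x+1}u_{t-1,x+1}
\]
is independent of $U_{t,x-1}$. Let $\Lambda_1$ range over four sets of legs of $B_{x-1}$: none, the row legs, the column legs, and all of them. Split $w$ along $\Pi_{B_{x-1}}$ and $Q_{B_{x-1}}$. Apply \eqref{c2} to the second part, with $B=B_{x-1}$ and $\Lambda=b$. Using \eqref{tri} twice, we get
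\[
\|P(w^+)\|_p\le C\big\|\,\|\Pi_{B_{x-1}}w\|^2\big\|_p+Cq^{-1}\max_{\Lambda_1}\big\|P_{\Lambda_1\cup b}(w)\big\|_p .
\]
The first term is at most $C\delta$, by \eqref{holes} and Lemma \ref{crude}. For the second, apply \eqref{c3} with $B=B_{x+1}=\{b,b'\}$ and $\Lambda=\Lambda_1$. The last three sets in the definition of $\NN_{\Lambda_1}$ are among those defining $\pi_{t-1,x+1}$. Therefore
\[
\big\|P_{\Lambda_1\cup b}(w)\big\|_p\le C\big(q^{-1}m_t+[\pi]_{t-1}\big)\le C(q^{-1/2}+\theta^t)m_t ,
\]
and $\|P(w^+)\|_p\le C\delta$.

\emph{Conclusion.} By \eqref{urec}, $g_{t,x}=cP(w^-+d)$ with $d=w^+-\Pi_aw^-$. The previous step and \eqref{Pia} give $\|P(d)\|_p\le C\delta$. Since $P^{1/2}$ is a norm,
\[
|P(w^-+d)-P(w^-)|\le2\sqrt{P(w^-)P(d)}+P(d).
\]
By \eqref{wminus}, the $L^p$ norm of the right side is at most $C(q^{-5/4}+\theta^{t/2})m_t$. It remains to use \eqref{wminus} again, together with $c=\frac12+O(q^{-2})$ and $\gamma_{t-1,x-1}=z_{t-1}(x)-q^{-2}z_{t-1}(x-2)$.
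\end{proof}

\begin{prop}\label{noise}
For $x+t$ odd and $t\geq0$,
\begin{equation}\label{xi}
\|\xi_{t+1}(x)\|_p\le C\big(q^{-2}+q^{-1}\theta^{t/2}\big)m_t .
\end{equation}
If $t\ge1$, then
\begin{equation}\label{V}
\E\Big|V_{t+1}(x)-\frac{z_{t-1}(x)^2}{8q^4}\Big|\le C\big(q^{-17/4}+q^{-2}\theta^{t/2}\big)m_t^2 .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{varf},
\[
\big|V_{t+1}(x)-2c^2q^{-2}g_{t,x}^2\big|\le C\big(q^{-6}\gamma_{t,x}^2+q^{-4}\pi_{t,x}^2\big).
\]
Lemma \ref{sharp}, or the bound $g_{0,x}\le1$ if $t=0$, gives $[g]_t\le C(q^{-1}+\theta^{t/2})m_t$. Proposition \ref{var}, applied conditionally on $\mathcal G_t$, gives $\|\xi_{t+1}(x)\|_p\le C\|V_{t+1}(x)^{1/2}\|_p$. This proves \eqref{xi}. By Lemma \ref{sharp} and the Cauchy--Schwarz inequality,
\[
\E\Big|g_{t,x}^2-\frac{z_{t-1}(x)^2}{4q^2}\Big|\le C\big(q^{-9/4}+\theta^{t/2}\big)m_t^2 .
\]
Together with the bound on $[\pi]_t$ and $2c^2=\frac12+O(q^{-2})$, this proves \eqref{V}.
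\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\ZZ^{(q)}$ be obtained from $z$ by the same rescaling and interpolation as $H^{(q)}$. It is enough to prove that $\ZZ^{(q)}$ converges to $\ZZ$, because $\ZZ$ is continuous and positive. We fix $T_0$ and consider times $t\le T_0q^8$. From now on constants may depend on $T_0$.

\subsubsection{Tightness}
Let $k_t$ be the law at time $t$ of the simple random walk started at $0$. Iterating \eqref{dshe}, we get
\begin{equation}\label{duh}
z_t(x)=\sum_yk_t(x-y)z_0(y)+\sum_{s=1}^t\sum_yk_{t-s}(x-y)\xi_s(y).
\end{equation}
In the lexicographic order, the $\xi_s(y)$ are martingale differences. By the inequalities of Burkholder and Minkowski, for deterministic coefficients $b_{s,y}$,
\begin{equation}\label{burk}
\Big\|\sum_{s,y}b_{s,y}\xi_s(y)\Big\|_p^2\le C\sum_{s,y}b_{s,y}^2\|\xi_s(y)\|_p^2 .
\end{equation}
Since $z_0\le1$ and $\sum_yk_r(y)^2\le(r+1)^{-1/2}$, \eqref{xi} yields
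\[
[z]_t^2\le2+C\sum_{s=1}^t\frac{q^{-4}+q^{-2}\theta^s}{\sqrt{t-s+1}}\,m_{s-1}^2 .
\]
For $\mu>0$, let $A=\max_{t\le T_0q^8}\exp(-\mu t/q^8)\,m_t^2$. This number is finite, since $z_t\le\lambda^{-t}$. The last inequality gives $A\le2+C(\mu^{-1/2}+q^{-2})A$. Choosing $\mu$ large, we obtain, for every $p$ and all large $q$,
\begin{equation}\label{mom}
m_t\le C\qquad(t\le T_0q^8).
\end{equation}

Let $t_0=\lceil8\log q\rceil$, so that $\theta^{t_0/2}\le q^{-1}$. Split \eqref{duh} as $z=z'+z''+z'''$, where $z'$ is the first sum, $z''$ contains the terms with $s\le t_0$, and $z'''$ contains the terms with $s>t_0$. We take $p=16$.

The initial data are bounded and converge locally uniformly. By the central limit theorem, the rescaled $z'$ converges locally uniformly to the solution of the heat equation started from $\exp(-H_0)$.

By \eqref{xi} and \eqref{mom}, $\|z''_t(x)\|_p\le Cq^{-1}$. A compact set contains $O(q^{12})$ rescaled lattice points. By Markov's inequality and a union bound, $z''$ tends to $0$ in probability, uniformly on compact sets.

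For $s>t_0$ we have $\|\xi_s(y)\|_p\le Cq^{-2}$. Let $(t,x),(t',x')\in\mathbb L$ with $t'\le t$, and set $k_r=0$ for $r<0$. We claim that
\[
\sum_{s\le t}\sum_y\big(k_{t-s}(x-y)-k_{t'-s}(x'-y)\big)^2\le C\big(|x-x'|+|t-t'|^{1/2}\big).
\]
Indeed, the terms with $s>t'$ contribute at most $2|t-t'|^{1/2}$. By Plancherel's formula, the others contribute
\begin{multline*}
\frac1\pi\int_{-\pi/2}^{\pi/2}\frac{\big|e^{i\omega(x-x')}(\cos\omega)^{t-t'}-1\big|^2}{\sin^2\omega}\,d\omega\\
\le C\int_{\mathbb R}\min\big(\omega^{-2},\,|x-x'|^2+|t-t'|\big)\,d\omega ,
\end{multline*}
which proves the claim. Hence \eqref{burk} gives
\[
\|z'''_t(x)-z'''_{t'}(x')\|_p^2\le C\bigg(\frac{|x-x'|}{q^4}+\Big(\frac{|t-t'|}{q^8}\Big)^{1/2}\bigg).
\]
This estimate extends to the affine interpolation. Since $z'''_0=0$ and $p/4>2$, Kolmogorov's criterion for two-parameter processes shows that the rescaled $z'''$ is tight. Therefore $\ZZ^{(q)}$ is tight.

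\subsubsection{Identification of the limit}
Let $\ZZ$ be a limit in distribution along a subsequence. Then $\ZZ_0=\exp(-H_0)$, and by \eqref{mom} the second moments of $\ZZ_T(X)$ are bounded uniformly in $T\le T_0$ and $X\in\mathbb R$. For $\varphi\in C_c^\infty(\mathbb R)$, write
\[
\langle z_t,\varphi\rangle_q=2q^{-4}\sum_{x:\ x+t\text{ even}}z_t(x)\varphi(x/q^4),\qquad
M_t^{(q)}=\sum_{s=1}^t\langle\xi_s,\varphi\rangle_q .
\]
The process $M^{(q)}$ is a $(\mathcal G_t)$-martingale. By \eqref{dshe},
\[
M_t^{(q)}=\langle z_t,\varphi\rangle_q-\langle z_0,\varphi\rangle_q-\frac1{2q^8}\sum_{s<t}\langle z_s,\varphi_q\rangle_q ,
\]
where
\[
\varphi_q(X)=q^8\big(\varphi(X+q^{-4})+\varphi(X-q^{-4})-2\varphi(X)\big)
\]
converges uniformly to $\varphi''$. Hence $M^{(q)}_{\lfloor q^8T\rfloor}$ converges, jointly with $\ZZ^{(q)}$, to the process $M_T$ of Proposition \ref{mp}.

By conditional independence, the predictable bracket of $M^{(q)}$ is
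\[
\langle M^{(q)}\rangle_t=4q^{-8}\sum_{s=1}^t\ \sum_{x:\ x+s\text{ even}}\varphi(x/q^4)^2\,V_s(x).
\]
The inner sum has $O(q^4)$ nonzero terms. We use \eqref{xi} for $s=1$ and \eqref{V} for $s\ge2$, together with \eqref{mom}. This gives
\[
\E\Big|\langle M^{(q)}\rangle_t-\frac1{4q^8}\sum_{s=0}^{t-2}\langle z_s^2,\varphi^2\rangle_q\Big|\le Cq^{-1/4}.
\]
So the bracket converges jointly to $\frac14\int_0^T\langle\ZZ_S^2,\varphi^2\rangle\,dS$. By \eqref{mom} with $p=4$, the martingales $M^{(q)}$ and $(M^{(q)})^2-\langle M^{(q)}\rangle$ are uniformly integrable in $q$ at each rescaled time. Their limits are therefore martingales. Proposition \ref{mp} identifies the law of $\ZZ$, and the theorem is proved. \qed

\section{Complementary remarks}

1) \emph{Proof of Corollary \ref{tw}.} Let $\tilde\ZZ$ solve $\partial_T\tilde\ZZ=\frac12\partial_X^2\tilde\ZZ+\tilde\ZZ\dot W$ with $\tilde\ZZ(0,\cdot)=1$. The convergence of the KPZ equation to the KPZ fixed point \cite{QS,Vi}, for flat initial data, implies that
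\[
2T^{-1/3}\big(\log\tilde\ZZ(T,0)+T/24\big)
\]
converges in distribution to the GOE Tracy--Widom law as $T\to\infty$. By the scaling of white noise, the solution of \eqref{she} with $H_0=0$ has the law of $\tilde\ZZ(T/16,X/4)$. Hence $(128/T)^{1/3}\big(T/384-H(T,0)\big)$ has the same limit, and Theorem \ref{main} completes the proof. By a diagonal argument, the convergence also holds along even times $t=t_q$ such that $t_q/q^8\to\infty$ slowly enough.

\medskip
2) The bound \eqref{mom} holds for every $p$. Therefore all the joint moments of the normalized purities $\ZZ^{(q)}(T,X)$ converge to those of $\ZZ$. These are the quantities studied by the replica method in \cite{ZN}.

\medskip
3) The proof of Theorem \ref{main} only needs $p\le16$. For $p=16$, the estimates of Section 3 are bounds on $\E\|\sigma-\E\sigma\|^{16}$ and $\E\zeta^{16}$, which are expectations of polynomials of degree at most $32$ in $U$ and in $\bar U$. So the theorem remains true, with the same limit, for independent gates drawn from any exact unitary $32$-designs.

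\medskip
4) Our argument rests on the linear recursion \eqref{dshe}, which is specific to the purity. It does not treat the von Neumann entropy or the other R\'enyi entropies. It also gives no information on the limit $t\to\infty$ at fixed $q$.

\end{document}
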